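\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Stable rank of operator fields]{The optimal stable rank estimate for algebras of operator fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\sr}{sr}

\begin{document}

\begin{abstract}
Let $\A$ be a $C_0(X)$-algebra with fibres $\A_t$ over a locally compact Hausdorff space of dimension $d$. We prove that $\sr(\A)\le \sup_t \sr(\A_t)+\lceil d/2\rceil$, together with a refinement in which fibres of large stable rank count only according to the dimension of the set on which they occur. Both estimates are optimal. In particular, $\sr(C([0,1]^2)\otimes\B)\le \sr(\B)+1$ for every $C^*$-algebra $\B$, which answers a question of Rieffel for $C^*$-algebras. As an application, we find the stable rank of the $C^*$-algebra of an arbitrary discrete nilpotent group.
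\end{abstract}

\maketitle

\section{Introduction}

The \emph{stable rank} $\sr(\A)$ of a $C^*$-algebra, defined by Rieffel [\textbf{18}], is a noncommutative counterpart of half the covering dimension. By a theorem of Herman and Vaserstein [\textbf{7}], it agrees with the Bass stable rank. In this paper we determine how far the stable rank of an algebra of operator fields can exceed the stable ranks of its fibres.

We work with $C_0(X)$-algebras. These include all maximal full algebras of operator fields, but they need not be unital and their norm functions need only be upper semicontinuous. For $Y\subseteq X$, let $\dim_c Y$ be the supremum of the covering dimensions of the compact subsets of $Y$, with $\dim_c\emptyset=-1$. Our main result is the following.

\begin{thm}
Let $X$ be a nonempty locally compact Hausdorff space with $d=\dim_c X<\infty$, and let $\A$ be a $C_0(X)$-algebra with fibres $\{\A_t\}_{t\in X}$.
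\begin{enumerate}
\item We have
\[
\sr(\A)\le \sup_{t\in X}\sr(C([0,1]^d)\otimes\A_t)\le \sup_{t\in X}\sr(\A_t)+\Big\lceil \frac d2\Big\rceil .
\]
\item If $X_j=\{t\in X:\sr(\A_t)\ge j\}$ for $j\ge1$, then
\[
\sr(\A)\le \sup_{j:\,X_j\ne\emptyset}\Big(j+\Big\lceil \frac{\dim_c X_j}{2}\Big\rceil\Big).
\]
\item If $m$ is a positive integer such that
\[
\dim_c\{t\in X:\sr(C([0,1]^k)\otimes\A_t)>m\}<k\qquad (k=0,1,\dots,d),
\]
then $\sr(\A)\le m$.
\end{enumerate}
Equality can hold throughout (1) for any $d$ and any value of $\sup_t\sr(\A_t)$. It can hold in (2) for any admissible values of the numbers $\dim_c X_j$.
\end{thm}

Ng and Sudo proved the first inequality in (1) for unital continuous fields over a cube [\textbf{12}], and then for continuous fields with unital fibres over $\sigma$-compact, locally compact metric spaces [\textbf{13}]. Together with [\textbf{18}] Corollary 7.2, their result gives the bound $\sup_t\sr(\A_t)+d$. For trivial fields over compact spaces, Nagisa, Osaka and Phillips [\textbf{11}] have $\sr(C(X)\otimes\B)\le\sr(\B)+\dim X$. As far as we know, these were the best general bounds in terms of the stable ranks of the fibres. Related estimates appear in [\textbf{19}], in [\textbf{1}] for stable rank one over one-dimensional spaces, and in [\textbf{14}] for the connected stable rank.

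Theorem 1.1 halves the dimension term. Parts (2) and (3), which are modelled on Va\u{\i}n\v{s}te\u{\i}n's refinement of the Hurewicz theorem on dimension-lowering maps (see [\textbf{5}]), improve on the estimate of [\textbf{12}] and [\textbf{13}] even over a circle.

The halving is already a problem for trivial fields over a square. Rieffel asked in [\textbf{18}] Question 1.8 whether tensoring with $C([0,1]^2)$ raises the stable rank by at most one. For $C^*$-algebras we show that it does.

\begin{thm}
For every $C^*$-algebra $\B$,
\[
\sr(C([0,1]^2)\otimes\B)\le\sr(\B)+1 .
\]
\end{thm}

The proof has two ingredients. The first is the division argument that Rieffel used for crossed products by $\Z$. It shows that \emph{holomorphic} discs of $(\sr(\B)+1)$-tuples can be perturbed to be unimodular. We multiply a loop by a high power of $z$, as Atiyah and Bott do in [\textbf{3}], to make it bound such a disc, and we deduce that the solutions of Bass's stable range problem form a simply connected set. The second ingredient is a selection lemma for open sets with highly connected fibres, which also yields Theorem 1.1.

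As an application, we show that
\[
\sr(C^*(\Gamma))=\lfloor r/2\rfloor+1
\]
for every discrete nilpotent group $\Gamma$, where $r$ is the torsion-free rank of $\Gamma/[\Gamma,\Gamma]$. The discrete Heisenberg groups were treated in [\textbf{12}], and finitely generated, torsion-free, two-step groups in [\textbf{13}]. The analogous formula is due to Sudo and Takai [\textbf{20}] for simply connected nilpotent Lie groups, and to Archbold and Kaniuth [\textbf{2}] for almost connected nilpotent groups. For a general nilpotent locally compact group, it is shown in [\textbf{2}] that the stable rank is finite exactly when the rank of the abelianization is finite.

We refer to [\textbf{18}] for stable rank, to [\textbf{22}] Appendix C for $C_0(X)$-algebras, and to [\textbf{5}] for dimension theory.

Throughout, $I=[0,1]$ and $\D$ is the closed unit disc. For a unital Banach algebra $\R$, we regard elements of $\R^m$ as columns, normed by the largest norm of an entry. The set $Lg_m(\R)$ consists of the \emph{unimodular} columns, that is, those $a$ with $ya=1$ for some row $y$. It is open, and it is dense exactly when $m\ge\sr(\R)$. For a $C^*$-algebra $\B$, we write $\B^+$ for $\B$ with a new unit adjoined, so that $\sr(\B)=\sr(\B^+)$, and we put
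\[
\sr_k(\B)=\sr(C(I^k)\otimes\B)\qquad(k\ge0).
\]
A space is $(k-1)$-connected if, for $0\le j\le k$, every map from $\partial I^j$ into it extends over $I^j$. Thus $(-1)$-connected means nonempty.

\section{Main results}

We use the following facts about $C^*$-algebras. The first five are [\textbf{18}] Proposition 1.7 and Theorems 4.3, 4.4, 5.1, 6.1 and 7.1. The last is the theorem of [\textbf{7}].
\begin{itemize}
\item[(S1)] $\sr(C(Y))=\lfloor(\dim Y)/2\rfloor+1$ for compact Hausdorff $Y$.
\item[(S2)] Stable rank does not increase on passing to ideals or quotients. In particular, $\sr_k(\B)\le\sr_{k+1}(\B)$.
\item[(S3)] An inductive limit of algebras of stable rank at most $m$ has stable rank at most $m$.
\item[(S4)] $\sr(\M_n(\B))=\lceil(\sr(\B)-1)/n\rceil+1$.
\item[(S5)] $\sr(\B\rtimes\Z)\le\sr(\B)+1$ for unital $\B$.
\item[(S6)] A unital $\B$ has $\sr(\B)\le m$ if and only if, for every $(a,b)\in Lg_{m+1}(\B)$ with $a\in\B^m$ and $b\in\B$, there is $c\in\B^m$ with $a+cb\in Lg_m(\B)$.
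\end{itemize}
In view of (S6), for a unital Banach algebra $\R$ and $(a,b)\in Lg_{m+1}(\R)$ we put
\[
\Omega_\R(a,b)=\{c\in\R^m: a+cb\in Lg_m(\R)\}.
\]
This is an open subset of $\R^m$.

The first two lemmas are adaptations of known arguments: the proof of [\textbf{18}] Theorem 7.1, and the proof that the Bass stable rank is at most the topological stable rank.

\begin{lem}
Let $\B$ be a unital $C^*$-algebra, and let $\R$ be the closure of the polynomial algebra $\B[z]$ in $C(\D,\B)$. Then $\sr(\R)\le\sr(\B)+1$.
\end{lem}

\begin{proof}
Suppose that $m=\sr(\B)+1$ is finite. The complement $O$ of the closure of $Lg_m(\R)$ is open and invariant under $GL_m(\R)$. Assume that it is nonempty. Put $\ell(0)=0$ and $\ell(p)=1+\deg p$ for a nonzero polynomial $p$. Choose a column of polynomials $(p_1,\dots,p_m)\in O$ with $\sum_i\ell(p_i)$ minimal.

No $p_i$ is zero, since replacing a zero entry by a small nonzero scalar gives a unimodular column. Let $p_i$ have degree $n_i$ and leading coefficient $\alpha_i$. After a permutation, $n_m$ is the largest degree. Since $m-1=\sr(\B)$, a small change of $\alpha_1,\dots,\alpha_{m-1}$ keeps the column in $O$, preserves the degrees, and ensures that $\sum_{i<m}y_i\alpha_i=1$ for some $y_i\in\B$. Now replace $p_m$ by
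\[
p_m-\sum_{i<m}\alpha_my_iz^{n_m-n_i}p_i .
\]
This row operation keeps the column in $O$ and decreases $\ell(p_m)$, a contradiction.
\end{proof}

\begin{lem}
Let $\R$ be a unital Banach algebra with $\sr(\R)\le m$, and let $(a,b)\in Lg_{m+1}(\R)$. Then $\Omega_\R(a,b)$ is dense in $\R^m$.
\end{lem}

\begin{proof}
Replacing $a$ by $a+c_0b$ preserves the unimodularity of $(a,b)$ and translates $\Omega_\R(a,b)$ by $-c_0$. So it is enough to approximate $0$.

Choose a row $y$ and $x\in\R$ with $ya+xb=1$. Take a small $\delta\in\R^m$ with $a+\delta\in Lg_m(\R)$. Then $u=1+y\delta$ and the matrix $T=1-\delta u^{-1}y$ are invertible. Since $y(a+\delta)=u-xb$, we have
\[
T(a+\delta)=a+\delta-\delta u^{-1}(u-xb)=a+(\delta u^{-1}x)b .
\]
Hence $\delta u^{-1}x\in\Omega_\R(a,b)$, and this element tends to $0$ with $\delta$.
\end{proof}

The next lemma is the main step.

\begin{lem}
Let $\B$ be a unital $C^*$-algebra, let $m\ge\sr(\B)+1$, and let $(a,b)\in Lg_{m+1}(\B)$. Then $\Omega=\Omega_\B(a,b)$ is nonempty, path connected and simply connected.
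\end{lem}

\begin{proof}
Let $\R$ be as in Lemma 2.1, so that $\sr(\R)\le m$. By Lemma 2.2, $\Omega$ is nonempty. Given $c_0,c_1\in\Omega$, the same lemma lets us approximate the polynomial $(1-z)c_0+zc_1$ by some $q\in\Omega_\R(a,b)$. The restriction of $q$ to $[0,1]$ is a path in $\Omega$ with endpoints as close as we like to $c_0$ and $c_1$. As $\Omega$ is open, it is path connected.

We next reduce to the case $a=e_1$, where $e_1,\dots,e_m$ is the standard basis of $\C^m\subseteq\B^m$. After a translation we may assume that $0\in\Omega$, so that $a\in Lg_m(\B)$. Since $m-1\ge\sr(\B)$, Lemma 2.2 allows us to add left multiples of $a_m$ to the other entries so that these become unimodular. Further row operations make the last entry $1$ and the others $0$. Hence $Ta=e_1$ for some $T\in GL_m(\B)$, and $c\mapsto Tc$ is a homeomorphism of $\Omega$ onto $\Omega_\B(e_1,b)$.

So let $a=e_1$. Consider the open subset
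\[
\E=\{(\lambda,c)\in(\C^m\setminus\{0\})\times\B^m:\ \lambda+cb\in Lg_m(\B)\}
\]
of $\C^m\times\B^m$. It is invariant under the action $g(\lambda,c)=(g\lambda,gc)$ of $GL_m(\C)$. The map $g\mapsto ge_1$ from $GL_m(\C)$ to $\C^m\setminus\{0\}$ has local sections. Therefore the projection $\E\to\C^m\setminus\{0\}$ is a locally trivial bundle, and its fibre over $e_1$ is $\Omega$. As $m\ge2$, the base has trivial $\pi_1$ and $\pi_2$. In particular $\pi_1(\Omega)\to\pi_1(\E)$ is injective.

Let $c:\T\to\Omega$ be a loop with $c(1)=0$. It remains to show that $z\mapsto(e_1,c(z))$ is null-homotopic in $\E$. By Fej\'er's theorem and the openness of $\Omega$, we may assume that $c(z)=\sum_{|j|\le N}c_jz^j$. Define
\[
h:\T^2\to\E,\qquad h(w,z)=(we_1,wc(z)).
\]
The loop $h(\cdot,1)$ lies in the simply connected subset $(\C^m\setminus\{0\})\times\{0\}$ of $\E$. Hence the loop $h(1,\cdot)$, which we wish to contract, is homotopic in $\E$ to
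\[
\gamma(z)=h(z^N,z)=(z^Ne_1,p(z)),\qquad p(z)=z^Nc(z).
\]
Here $p$ is a polynomial, so $p\in\R^m$.

For $\eta>0$, put $\lambda(z)=z^Ne_1+\eta e_2$. The second entry of $\lambda$ is invertible, so $(\lambda,b)\in Lg_{m+1}(\R)$. By Lemma 2.2 there is $q\in\R^m$ with $\|q-p\|<\eta$ and $\lambda+qb\in Lg_m(\R)$. Then $z\mapsto(\lambda(z),q(z))$ maps the whole disc $\D$ into $\E$, and on $\T$ it is within $\eta$ of $\gamma$. For small $\eta$, the straight-line homotopy from this boundary loop to $\gamma$ stays in $\E$. Thus $\gamma$ is null-homotopic.
\end{proof}

We now turn to the selection lemma. The construction by successive cones follows Uspenskij [\textbf{21}]. Hypotheses on the dimension of closed subsets of an exceptional set are familiar from the work of Michael [\textbf{10}].

\begin{lem}
Let $X$ be a compact Hausdorff space with $\dim X\le d<\infty$, let $E$ be a Banach space, and let $W\subseteq X\times E$ be open. Put $W_t=\{c\in E:(t,c)\in W\}$. Suppose that
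\[
\dim_c\{t\in X: W_t\text{ is not $(k-1)$-connected}\}<k\qquad(k=0,\dots,d).
\]
Then there is a continuous $s:X\to E$ with $s(t)\in W_t$ for all $t$.
\end{lem}

\begin{proof}
Consider disjoint finite sets $V_0,\dots,V_{k-1}$ of vertices, possibly empty, together with an open set $U_v\subseteq X$ and a function $\psi_v\in C(X,\mathbb R)$ for each vertex $v$. For $t\in X$, let $N(t)$ be the following simplicial complex: its simplices are the sets of vertices $v$ with $t\in\overline{U_v}$ that contain at most one member of each $V_j$. Thus $\dim N(t)\le k-1$. Let $N=\bigcup_tN(t)$. We identify these finite complexes with their geometric realizations.

Say that $v\in V_j$ \emph{leads} at $t$ if $\psi_v(t)>0$ and $\psi_v(t)>\psi_w(t)$ for all other $w\in V_j$. We call these data, together with a continuous map $\phi:N\to E$, a \emph{system of order $k$} if:
\begin{enumerate}
\item[(a)] $\phi(N(t))\subseteq W_t$ for all $t$;
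\item[(b)] $\psi_v<0$ on $X\setminus U_v$ for all $v$;
\item[(c)] at each $t\in X$, either some vertex leads, or each $V_j$ with $j<k$ contains a vertex $v$ with $\psi_v(t)>0$.
\end{enumerate}
The empty data form a system of order $0$.

\smallskip
\emph{Claim.} Given a system of order $k$ and a closed set $F$ with $\dim F<k$, we can change the functions $\psi_v$ so that (b) and (c) still hold and some vertex leads at every point of $F$.

For $k=0$ the set $F$ is empty, so let $k\ge1$. By compactness, (b) and (c) survive small uniform perturbations of $\psi=(\psi_v)$. Fix distinct $v_j,w_j\in V_j$ for each $j<k$, and consider those $\psi$ for which the map
\[
(\psi_{v_j}-\psi_{w_j})_{j<k}:F\to\mathbb R^k
\]
has no zero. They form an open set. This set is dense, by Tietze's theorem and the fact that maps avoiding $0$ are dense in $C(F,\mathbb R^k)$ when $\dim F<k$. There are only finitely many choices of the pairs $v_j,w_j$, so one small perturbation works for all of them.

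If now no vertex led at some $t\in F$, then by (c) the maximum of $\psi_v(t)$ over each $V_j$ would be positive and attained at least twice. This has just been excluded, and the claim follows.

\smallskip
Given a system of order $k\le d$, we construct one of order $k+1$. Let $G$ be the set of $t$ such that $\phi|_{N(t)}$ extends to a map $\phi_t$ from the cone over $N(t)$ into $W_t$. (The cone over the empty complex is a point.) Then $G$ contains every $t$ for which $W_t$ is $(k-1)$-connected.

For $t\in G$, the image of $\phi_t$ is compact. So $t$ has an open neighbourhood $O_t$ such that, for all $u\in O_t$, we have $N(u)\subseteq N(t)$ and the image of $\phi_t$ lies in $W_u$. In particular $O_t\subseteq G$. Hence $F=X\setminus G$ is closed, and $\dim F<k$ by hypothesis. Apply the claim to $F$. The set $C$ of points at which no vertex leads is then a compact subset of $G$.

Cover $C$ by finitely many open sets $U_v$, indexed by a new set $V_k$, such that $\overline{U_v}\subseteq O_{t_v}$ for some $t_v\in C$. By Urysohn's lemma there are functions $\psi_v$, $v\in V_k$, which satisfy (b) and have $\max_{v\in V_k}\psi_v>0$ on $C$. Then (c) holds for the enlarged data.

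Each new simplex has the form $\{v\}\cup\sigma$, where $v\in V_k$ and $\sigma$ is empty or is a simplex of the old complex $N(u)$ for some $u\in\overline{U_v}$. Since $N(u)\subseteq N(t_v)$, we may define $\phi$ on this simplex to be $\phi_{t_v}$, with $v$ as the cone point. Simplices with different new vertices meet only in the old complex, so $\phi$ is well defined and continuous. Condition (a) holds by the choice of $O_{t_v}$.

We thus obtain a system of order $d+1$. By the claim with $F=X$, we may assume that some vertex leads at every point. For $v\in V_j$, put
\[
\mu_v=\max\big(\{0\}\cup\{\psi_w:w\in V_j,\ w\neq v\}\big),\qquad \theta_v=\max(0,\psi_v-\mu_v).
\]
Then $\theta_v$ is continuous, and it is positive exactly where $v$ leads. At most one vertex of each $V_j$ leads at $t$, so by (b) the leading vertices span a simplex of $N(t)$. Therefore
\[
s(t)=\phi\Big(\sum_v\theta_v(t)\,v\Big/\sum_v\theta_v(t)\Big)
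\]
is continuous and lies in $W_t$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Since $C(I^2,\B)$ is an ideal in $C(I^2,\B^+)$, we may assume that $\B$ is unital. Suppose that $m=\sr(\B)+1$ is finite, and let $(a,b)\in Lg_{m+1}(C(I^2,\B))$. The set
\[
W=\{(t,c)\in I^2\times\B^m: a(t)+cb(t)\in Lg_m(\B)\}
\]
is open, and $W_t=\Omega_\B(a(t),b(t))$ is $1$-connected for every $t$ by Lemma 2.3. Lemma 2.4 gives $c\in C(I^2,\B)^m$ such that $f=a+cb$ is unimodular at every point. Then $\sum_if_i^*f_i$ is invertible at every point, so $f\in Lg_m(C(I^2,\B))$. Now apply (S6).
\end{proof}

Lemmas 2.1--2.3 do not use the involution. Hence, for a unital complex Banach algebra $\B$, the same argument bounds the Bass stable rank of $C(I^2,\B)$ by $\sr(\B)+1$. We do not know whether this bound holds for the topological stable rank in that generality.

Iterating Theorem 1.2 and using (S2), we obtain
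\begin{equation}
\sr_k(\B)\le\sr(\B)+\lceil k/2\rceil\qquad(k\ge0)\tag{$*$}
\end{equation}
for every $C^*$-algebra $\B$. To pass to fields, we need a higher-dimensional form of the connectedness statement in [\textbf{15}] Lemma 2.4.

\begin{lem}
Let $\pi:\A\to\B$ be a surjective $*$-homomorphism, and suppose that $\sr_k(\B)\le m$. Let $\epsilon>0$, and let $a\in(\B^+)^m$ have nonzero scalar part $\lambda\in\C^m$. Then the open set
\[
U=\{c\in\A^m:\|c\|<\epsilon,\ a+\pi(c)\in Lg_m(\B^+)\}
\]
is $(k-1)$-connected.
\end{lem}

\begin{proof}
Let $0\le j\le k$, and let $\gamma:\partial I^j\to U$ be continuous. Extend $\gamma$ to a map from $I^j$ into the open $\epsilon$-ball of $\A^m$. The algebra $\mathcal D=C(I^j,\B)$ has stable rank at most $m$, so we can approximate $f=a+\pi\circ\gamma\in(\mathcal D^+)^m$ by some $f'\in Lg_m(\mathcal D^+)$. The scalar part of $f'$ is close to $\lambda\neq0$. After multiplying $f'$ by a scalar matrix close to the identity, we may assume that its scalar part equals $\lambda$.

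Then $f'-f$ is a small element of $\mathcal D^m$, and it lifts to a small $\delta\in C(I^j,\A)^m$. If $\delta$ is small enough, then $\gamma+\delta$ maps $I^j$ into $U$, and on $\partial I^j$ the straight-line homotopy from $\gamma$ to $\gamma+\delta$ stays in $U$. So $\gamma|_{\partial I^j}$ extends to a map $I^j\to U$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
We begin with (3). Let $X^+=X\cup\{\infty\}$ be the one-point compactification. Every closed subset missing $\infty$ has dimension at most $d$, so $\dim X^+\le d$ by Dowker's theorem (see [\textbf{5}]). Regard $\A$ as a $C(X^+)$-algebra with $\A_\infty=0$, and write $a\mapsto a(t)$ for the quotient map $\A^+\to\A_t^+$. For $a\in\A$, the function $t\mapsto\|a(t)\|$ is upper semicontinuous on $X^+$, and its maximum is $\|a\|$. Moreover, every irreducible representation of $\A^+$ factors through some $\A_t^+$.

Let $\epsilon>0$, and let $a\in(\A^+)^m$ have nonzero scalar part. Such columns are dense. Put
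\[
W=\{(t,c)\in X^+\times\A^m:\|c\|<\epsilon,\ a(t)+c(t)\in Lg_m(\A_t^+)\}.
\]
This set is open. Indeed, given $(t,c)\in W$, lift a left inverse of $a(t)+c(t)$ to a row $y$ over $\A^+$. Then $1-y(a+c)$ belongs to $\A$ and vanishes at $t$. By upper semicontinuity, $\|(1-y(a+c'))(u)\|<1$ for all $(u,c')$ near $(t,c)$.

By Lemma 2.5, $W_t$ is $(k-1)$-connected whenever $\sr_k(\A_t)\le m$. This condition always holds at $t=\infty$. So the hypothesis of (3) implies that of Lemma 2.4, and there is a continuous $s:X^+\to\A^m$ with $s(t)\in W_t$ for all $t$.

The graph of $s$ is compact and $W$ is open, so every map uniformly close to $s$ has the same property. Using a partition of unity, we may therefore assume that $s(t)=\sum_if_i(t)c_i$, a finite sum with $f_i\in C(X^+)$ and $c_i\in\A^m$. Put $c=\sum_if_ic_i\in\A^m$. Then $c$ and $s(t)$ have the same image in $\A_t^m$. Hence $\|c\|\le\epsilon$, and $a(t)+c(t)$ is unimodular for every $t$. It follows that the positive element $\sum_j(a_j+c_j)^*(a_j+c_j)$ is invertible in every irreducible representation of $\A^+$, and so it is invertible. Thus $a+c\in Lg_m(\A^+)$, which proves (3).

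For the first inequality of (1), assume that $m=\sup_t\sr_d(\A_t)$ is finite. Then all the sets in (3) are empty, so $\sr(\A)\le m$. The second inequality is $(*)$.

For (2), assume that the right-hand side $m$ is finite. Fix $k$, and suppose that $Z=\{t:\sr_k(\A_t)>m\}$ is nonempty. By $(*)$, we have $Z\subseteq X_j$ for $j=\max(1,m+1-\lceil k/2\rceil)$. Then
\[
\lceil(\dim_cX_j)/2\rceil\le m-j<\lceil k/2\rceil ,
\]
so $\dim_cZ\le\dim_cX_j<k$. Thus (3) applies.

It remains to exhibit the cases of equality. By (S1), the algebra $C(I^{2j-1})$ has stable rank $j$, while
\[
\sr(C(I^d)\otimes C(I^{2j-1}))=j+\lceil d/2\rceil .
\]
This settles (1). For (2), the admissible values with finite right-hand side are the sequences $d_1\ge\dots\ge d_n\ge0$. Let $X$ be the disjoint union of the cubes $I^{d_j}$, and take the trivial field with fibre $C(I^{2j-1})$ over the $j$th cube. Then $\dim_cX_j=d_j$ for $j\le n$, the set $X_{n+1}$ is empty, and $\sr(\A)=\max_j(j+\lceil d_j/2\rceil)$.
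\end{proof}

Finite dimensionality cannot be omitted from (3), even if the hypothesis is assumed for all $k$. Kucerovsky and Ng [\textbf{9}] constructed a field of infinite stable rank whose fibres are the compact operators $\mathcal K$, whereas $\sr_k(\mathcal K)\le2$ for all $k$ by (S1), (S3) and (S4).

The estimate $(*)$ also doubles the usual stable range for the homotopy groups of general linear groups (compare [\textbf{4}]).

\begin{cor}
Let $\B$ be a unital $C^*$-algebra with $\sr(\B)=n<\infty$, and let $r\ge n$. The natural map $\pi_k(GL_r(\B))\to K_{k+1}(\B)$ is bijective for $k\le2(r-n)$ and surjective for $k=2(r-n)+1$. In particular, if $\sr(\B)=1$, then every element of $K_0(\B)$ is represented by a loop in the unitary group of $\B$.
\end{cor}

\begin{proof}
Let $m>r$ and $j\le2(m-n)$. By $(*)$, every map $I^j\to\B^m$ can be approximated by maps into $Lg_m(\B)$. As in Lemma 2.5, it follows that $Lg_m(\B)$ is $(2(m-n)-1)$-connected, and hence $(2(r-n)+1)$-connected. Now use the exact sequence
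\[
\pi_{k+1}(Lg_m(\B))\to\pi_k(GL_{m-1}(\B))\to\pi_k(GL_m(\B))\to\pi_k(Lg_m(\B))
\]
of [\textbf{4}] for each $m>r$, followed by Bott periodicity.
\end{proof}

For the application to groups we need one more lemma. It uses the matrix argument of [\textbf{13}] Lemma 2.3, applied to the Jiang--Su algebra $\mathcal Z$.

\begin{lem}
Let $\B$ be a unital $C^*$-algebra of finite stable rank with $\B\cong\B\otimes\mathcal Z$. Then $\sr(\B)\le2$.
\end{lem}

\begin{proof}
By [\textbf{8}], $\mathcal Z$ is an inductive limit of algebras
\[
Z_{p,q}=\{f\in C(I,\M_p\otimes\M_q):f(0)\in\M_p\otimes1,\ f(1)\in1\otimes\M_q\}
\]
with $p,q\to\infty$. The fibres of the $C(I)$-algebra $\B\otimes Z_{p,q}$ are $\M_n(\B)$ with $n\in\{p,q,pq\}$. Since $\sr_1(\B)$ is finite, (S4) gives $\sr_1(\M_n(\B))\le2$ for all large $n$. So $\sr(\B\otimes Z_{p,q})\le2$ for large $p$ and $q$, by Theorem 1.1(1). The result follows from (S3).
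\end{proof}

We also rely on two results about nilpotent groups. First, every primitive ideal of the $C^*$-algebra of a discrete nilpotent group is maximal [\textbf{17}]. Second, Enstad and Vilalta ([\textbf{6}] Theorem B) proved that a twisted group $C^*$-algebra of a finitely generated nilpotent group absorbs $\mathcal Z$ tensorially if it is \emph{nowhere scattered}. This means that no nonzero ideal of a quotient is isomorphic to the compact operators on a Hilbert space.

\begin{thm}
Let $\Gamma$ be a discrete nilpotent group, let $\Gamma'=[\Gamma,\Gamma]$, and let $r=\dim_\Q\big((\Gamma/\Gamma')\otimes\Q\big)$. Then
\[
\sr(C^*(\Gamma))=\lfloor r/2\rfloor+1 ,
\]
where both sides are infinite if $r$ is infinite.
\end{thm}

\begin{proof}
The dual of $\Gamma/\Gamma'$ has covering dimension $r$, and $C^*(\Gamma/\Gamma')$ is a quotient of $C^*(\Gamma)$. So the lower bound follows from (S1) and (S2). For the upper bound, let $r$ be finite and put $m=\lfloor r/2\rfloor+1$. Write $\Gamma=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ for the lower central series.

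We first reduce to finitely generated groups. Choose $g_1,\dots,g_r$ whose images form a basis of $(\Gamma/\Gamma')\otimes\Q$, and let $H$ be the subgroup they generate. Then every $g\in\Gamma$ has a positive power in $H$. This is standard, and follows by induction on the nilpotency class $c$. It is clear for $c\le1$. For $c\ge2$, the induction hypothesis gives $g^k=hx$ with $k\geq 1$, $h\in H$ and $x$ in the central subgroup $\Gamma_c$. This subgroup is generated by $c$-fold commutators, which are multi-additive functions of their arguments in $\Gamma/\Gamma'$. So $x^l\in H$ for some $l\ge1$, and $g^{kl}=h^lx^l\in H$.

Consequently, if $H\subseteq K\subseteq\Gamma$, then a homomorphism $K\to\Q$ is determined by its values at $g_1,\dots,g_r$. So the abelianization of $K$ has rank at most $r$. By (S3), applied to the finitely generated subgroups $K$ containing $H$, we may assume that $\Gamma$ is finitely generated. We then argue by induction on the Hirsch length.

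Suppose first that $\Gamma'$ is finite. Each generator of $\Gamma$ has a centralizer of finite index, so $\Gamma$ has a central subgroup of finite index isomorphic to $\Z^r$. Thus $C^*(\Gamma)$ is a $C(\T^r)$-algebra with finite-dimensional fibres. The first inequality of Theorem 1.1(1), with (S1) and (S4), gives $\sr(C^*(\Gamma))\le m$.

Now suppose that $\Gamma'$ is infinite. If $r\le1$, then $H\cap\Gamma'$ is trivial, so $\Gamma'$ is a torsion group and hence finite. Therefore $r\ge2$ and $m\ge2$. Let $\Gamma_i$, where $i\ge2$, be the last infinite term of the lower central series. Take $g\in\Gamma_i$ of infinite order. After passing to a power, we may assume that $g$ centralizes the finite group $\Gamma_{i+1}$. The conjugates of $g$ lie in $g\Gamma_{i+1}$, so $z=g^{|\Gamma_{i+1}|}$ is a central element of infinite order, and it lies in $\Gamma'$. It makes $C^*(\Gamma)$ a $C(\T)$-algebra, whose fibre $\A_\lambda$ is the quotient by the relation $z=\lambda1$.

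If $\lambda^q=1$ for some $q\ge1$, then $\A_\lambda$ is a quotient of $C^*(\Gamma/\langle z^q\rangle)$. The group $\Gamma/\langle z^q\rangle$ has the same abelianization as $\Gamma$ and smaller Hirsch length. So $\sr(\A_\lambda)\le m$ by induction.

Suppose that $\lambda$ is not a root of unity. Then $\A_\lambda$ has no nonzero finite-dimensional representation, because $z\in\Gamma'$ has determinant $1$ in every finite-dimensional representation of $\Gamma$. If $\A_\lambda$ were not nowhere scattered, the image of some irreducible representation would contain the compact operators. That image is simple by [\textbf{17}], and it is unital, so it would be finite dimensional. Hence $\A_\lambda$ is nowhere scattered. It is a twisted group $C^*$-algebra of $\Gamma/\langle z\rangle$ by [\textbf{16}] Theorem 1.2, and so $\A_\lambda\cong\A_\lambda\otimes\mathcal Z$ by [\textbf{6}].

The torsion subgroup of $\Gamma$ is finite, and the quotient by it has a central series with infinite cyclic factors. So $C^*(\Gamma)$ arises from a finite-dimensional algebra by finitely many crossed products by $\Z$. By (S5), (S2) and $(*)$, the algebra $C(I)\otimes\A_\lambda$ has finite stable rank. Lemma 2.7 now gives $\sr_1(\A_\lambda)\le2\le m$.

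We have shown that $\sr(\A_\lambda)\le m$ for all $\lambda$, and that $\sr_1(\A_\lambda)\le m$ outside the roots of unity. A countable compact set has dimension at most $0$. So Theorem 1.1(3) gives $\sr(C^*(\Gamma))\le m$.
\end{proof}

The last step needs part (3) of Theorem 1.1. For instance, let $\Gamma$ be the direct product of $\Z$ and the $3\times3$ integer Heisenberg group, and let $z$ generate $\Gamma'$. The fibre at $\lambda=1$ is $C(\T^3)$, so the estimate of [\textbf{12}] and [\textbf{13}] for this field gives nothing better than $3$. The true stable rank, given by (3), is $2$.

\section*{References}

\newcounter{refs}
\begin{list}{\textbf{\arabic{refs}}}{\usecounter{refs}}

\item \textsc{R. Antoine, J. Bosa, F. Perera and H. Petzka},
`Geometric structure of dimension functions of certain continuous fields',
\emph{J. Funct. Anal.}, 266, (2014), 2403--2423.

\item \textsc{R. J. Archbold and E. Kaniuth},
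`On the stable rank and real rank of group $C^*$-algebras of nilpotent locally compact groups',
\emph{Math. Scand.}, 97, (2005), 89--103.

\item \textsc{M. F. Atiyah and R. Bott},
`On the periodicity theorem for complex vector bundles',
\emph{Acta Math.}, 112, (1964), 229--247.

\item \textsc{G. Corach and A. R. Larotonda},
`Stable range in Banach algebras',
\emph{J. Pure Appl. Algebra}, 32, (1984), 289--300.

\item \textsc{R. Engelking},
\emph{Theory of dimensions, finite and infinite},
Heldermann, 1995.

\item \textsc{U. Enstad and E. Vilalta},
`$\mathcal Z$-stability of twisted group $C^*$-algebras of nilpotent groups',
arXiv:2503.18088.

\item \textsc{R. Herman and L. N. Vaserstein},
`The stable range of $C^*$-algebras',
\emph{Invent. Math.}, 77, (1984), 553--555.

\item \textsc{X. Jiang and H. Su},
`On a simple unital projectionless $C^*$-algebra',
\emph{Amer. J. Math.}, 121, (1999), 359--413.

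\item \textsc{D. Kucerovsky and P. W. Ng},
`Infinite stable rank for a continuous field algebra with fibres $\mathcal K$',
\emph{J. Operator Theory}, 54, (2005), 377--386.

\item \textsc{E. Michael},
`Continuous selections and finite-dimensional sets',
\emph{Pacific J. Math.}, 87, (1980), 189--197.

\item \textsc{M. Nagisa, H. Osaka and N. C. Phillips},
`Ranks of algebras of continuous $C^*$-algebra valued functions',
\emph{Canad. J. Math.}, 53, (2001), 979--1030.

\item \textsc{P. W. Ng and T. Sudo},
`On the stable rank of algebras of operator fields over an $n$-cube',
arXiv:math/0203115.

\item \textsc{P. W. Ng and T. Sudo},
`On the stable rank of algebras of operator fields over metric spaces',
arXiv:math/0205119.

\item \textsc{A. Nirbhay and P. Vaidyanathan},
`Homotopical stable ranks for certain $C^*$-algebras associated to groups',
arXiv:2006.00542.

\item \textsc{V. Nistor},
`Stable range for tensor products of extensions of $K$ by $C(X)$',
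\emph{J. Operator Theory}, 16, (1986), 387--396.

\item \textsc{J. Packer and I. Raeburn},
`On the structure of twisted group $C^*$-algebras',
\emph{Trans. Amer. Math. Soc.}, 334, (1992), 685--718.

\item \textsc{D. Poguntke},
`Discrete nilpotent groups have a $T_1$ primitive ideal space',
\emph{Studia Math.}, 71, (1981/82), 271--275.

\item \textsc{M. A. Rieffel},
`Dimension and stable rank in the $K$-theory of $C^*$-algebras',
\emph{Proc. London Math. Soc.}, (3), 46, (1983), 301--333.

\item \textsc{T. Sudo},
`Stable rank of $C^*$-algebras of continuous fields',
\emph{Tokyo J. Math.}, 28, no. 1, (2005).

\item \textsc{T. Sudo and H. Takai},
`Stable rank of the $C^*$-algebras of nilpotent Lie groups',
\emph{Internat. J. Math.}, 6, (1995), 439--446.

\item \textsc{V. V. Uspenskij},
`A selection theorem for $C$-spaces',
\emph{Topology Appl.}, 85, (1998), 351--374.

\item \textsc{D. P. Williams},
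\emph{Crossed products of $C^*$-algebras},
Mathematical Surveys and Monographs, 134, Amer. Math. Soc., 2007.

\end{list}

\end{document}
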